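# Norms and completeness of the Bethe states of the Hubbard model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Bethe states of the one-dimensional Hubbard model on a ring of $L$ sites with twisted boundary conditions. We first derive composition rules for their scalar products and use them to prove the determinant formula for the norm conjectured by Göhmann and Korepin. Next we show that, in the usual range of fillings, the nested Bethe Ansatz equations have finitely many regular solutions and that these give linearly independent states. For every non-zero coupling and all twists outside an algebraic curve there are exactly $4^L$ regular solutions, and their states form a basis. The string hypothesis is not used. As an application we prove that the real ground-state solution of the Lieb–Wu equations is unique and that its wave function never vanishes.

## 1 Introduction

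The Bethe Ansatz reduces the diagonalization of an integrable Hamiltonian to a system of algebraic equations

$$a_j(t_1,\dots,t_n)=1,\qquad j=1,\dots,n, \tag{1}$$

and attaches a vector to each solution. The outcome is conditional, since the vector is an eigenvector only if it is not zero. One must still find which vectors survive, what their norms are, and whether they span the space of states. For spin chains the key to these questions is Gaudin's rule that the squared norm is proportional to the Jacobian of (1). Korepin proved it for the six-vertex $R$-matrix [1]. It was later extended to $gl(n)$ and $gl(m|n)$ models [2–4] and used to establish completeness at generic parameters [3].

These works do not cover the Hubbard model. Its nested equations were found by Lieb and Wu [5] and its explicit wave functions by Woynarovich [6]. After Shastry discovered the $R$-matrix [7], Martins and Ramos [8] constructed the eigenvectors and eigenvalues of the transfer matrix algebraically and treated twisted boundary conditions. Their solution is conditional in the above sense.

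To our knowledge, the subsequent progress on the three questions is the following. Göhmann and Korepin [9] conjectured the norm formula. They verified it without down spins, for up to three electrons with one down spin, and at infinite coupling. The counting of states by Essler, Korepin and Schoutens [10] assumes the string hypothesis, while the direct enumeration in [11] concerns one down spin. Separation of variables provides a basis for the inhomogeneous model, but does not relate it to the Bethe equations [12]. The integral representation of [13] applies to the infinite lattice. Goldbaum [14] proved that the ground-state Bethe vector is non-zero at low density, and in general for all but finitely many couplings.

In this paper we prove the norm formula for arbitrary particle numbers, coupling and twists. We also prove non-vanishing of the Bethe vectors and, for generic twists, their completeness. We work with the explicit wave functions of [6], in terms of which the conjecture was stated.

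Several tools come from earlier work. The splitting of the chain, the sum formula with a free vacuum function and the domain wall determinant are due to Korepin and Izergin [1,15,16]. The use of the Grothendieck residue to prove non-vanishing follows an idea of Mukhin, Tarasov and Varchenko for Gaudin models [17]. Section 5 uses Woynarovich's complementary solutions [18] and Wronskian relations of the kind found in the Hubbard $Q$-system [19]. The main new step is to build a "highest coefficient" for the Hubbard model from the Schrödinger equation on a half-line, without using Shastry's $R$-matrix.

Section 2 reviews the Bethe states and states the results. Section 3 contains the composition rules, which are applied to scalar products in section 4. In section 5 we count the solutions. Section 6 deals with the Hermitian model and its real solutions, and section 7 contains our conclusions. Three appendices supply two technical proofs and an explicit check.

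## 2 The twisted Hubbard model and its Bethe states

We consider the Hamiltonian

$$H=-\sum_{x=1}^{L}\sum_{\sigma=\uparrow,\downarrow}\left(c^\dagger_{x\sigma}c_{x+1\,\sigma}+c^\dagger_{x+1\,\sigma}c_{x\sigma}\right)+U\sum_{x=1}^{L}n_{x\uparrow}n_{x\downarrow}, \tag{2}$$

with $c_{L+1\,\sigma}=\kappa_\sigma c_{1\sigma}$ and $c^\dagger_{L+1\,\sigma}=\kappa_\sigma^{-1}c^\dagger_{1\sigma}$. Unless stated otherwise, the coupling $U=4u$ and the twists $\kappa_\uparrow,\kappa_\downarrow$ are arbitrary non-zero complex numbers.

The sector with $N$ electrons and $M$ down spins has dimension $d=\binom LM\binom L{N-M}$. Its basis vectors $c^\dagger_{x_N\sigma_N}\cdots c^\dagger_{x_1\sigma_1}|0\rangle$ are labelled by configurations $\mathbf x$ with $x_1\le\dots\le x_N$. On a doubly occupied site the up spin is listed first.

A Bethe state depends on charge rapidities $z_j=e^{ik_j}$ and spin rapidities $\lambda_l$. We collect them in a set $t=\{z_1,\dots,z_N;\lambda_1,\dots,\lambda_M\}$ of $n=N+M$ elements, and we write

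$$s_j=s(z_j)=\frac{z_j-1/z_j}{2i},\qquad e(x)=\frac{x-iu}{x+iu}.$$

We call $t$ *regular* if

$$z_j\ne0,\qquad z_i\ne z_j,\qquad \lambda_l-\lambda_m\ne0,\pm2iu,\qquad \lambda_l-s_j\ne\pm iu \tag{3}$$

for $i\neq j$ and $l\ne m$. Let $y_1<\dots<y_M$ be the indices $j$ for which $\sigma_j=\downarrow$. The wave function is [6,9]

$$\psi(\mathbf x|t)=\sum_{P\in S_N}\sum_{\pi\in S_M}\operatorname{sgn}(P)\prod_{j}z_{Pj}^{x_j}\prod_{l<m}\frac{\lambda_{\pi l}-\lambda_{\pi m}-2iu}{\lambda_{\pi l}-\lambda_{\pi m}}\prod_{l}\Big[\frac{2iu}{\lambda_{\pi l}-s_{Py_l}+iu}\prod_{j<y_l}e(\lambda_{\pi l}-s_{Pj})\Big]. \tag{4}$$

We take the following fact from [20, chapter 3]; see also [13, section 3]. For every regular $t$, the function (4) solves the Schrödinger equation on the infinite lattice with energy $E(t)=-\sum_j(z_j+1/z_j)$.

Let $\Psi(t)$ be its restriction to the sites $1,\dots,L$. It satisfies $H\Psi(t)=E(t)\Psi(t)$ when

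$$z_j^L=\kappa_\uparrow\prod_{l}e(\lambda_l-s_j),\qquad \prod_{j}e(\lambda_l-s_j)=\frac{\kappa_\downarrow}{\kappa_\uparrow}\prod_{m\ne l}\frac{\lambda_l-\lambda_m-2iu}{\lambda_l-\lambda_m+2iu}. \tag{5}$$

Apart from conventions for holes and twist angles, these are the nested equations of [8]. We identify solutions that differ by a relabelling.

Put $t^\vee=\{1/z_j;-\lambda_l\}$. The map $t\mapsto t^\vee$ sends regular solutions to regular solutions for the inverse twists, which describe the transpose of $H$. The natural pairing is therefore

$$\langle t'|t\rangle=\sum_{\mathbf x\subset[1,L]}\psi(\mathbf x|t'^\vee)\,\psi(\mathbf x|t). \tag{6}$$

With $\theta_p(x)=2\arctan(x/pu)$, the logarithmic form of (5) involves the functions

$$\chi_j=Lk_j-\sum_l\theta_1(\lambda_l-s_j),\qquad \chi_{N+l}=\sum_j\theta_1(\lambda_l-s_j)-\sum_m\theta_2(\lambda_l-\lambda_m). \tag{7}$$

The Gaudin matrix $\mathcal G=\partial\chi/\partial(k,\lambda)$ does not depend on the choice of branches. We shall prove the following statements.

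**(I)** For regular solutions $t'\ne t$ one has $\langle t'|t\rangle=0$, while

$$\langle t|t\rangle=\Big(\frac U2\Big)^M\prod_{l<m}\Big(1+\frac{U^2}{4(\lambda_l-\lambda_m)^2}\Big)\det\mathcal G. \tag{8}$$

**(II)** Suppose that

$$\big(2M\le N\ \text{ or }\ \kappa_\uparrow\ne\kappa_\downarrow\big)\quad\text{and}\quad\big(N\le L\ \text{ or }\ \kappa_\uparrow\kappa_\downarrow\ne(-1)^L\big). \tag{9}$$

Then (5) has finitely many regular solutions, and their vectors $\Psi(t)$ are linearly independent. In particular, none of them is zero. For $2M\le N\le L$ this holds at all twists, including the periodic point.

**(III)** For every $L$ and every $U\ne0$ there is a non-zero polynomial $\mathcal D(\kappa_\uparrow,\kappa_\downarrow)$ with the following property. If $\mathcal D\ne0$, each sector has exactly $d$ regular solutions, all with $\det\mathcal G\neq0$. The $4^L$ vectors $\Psi(t)$ then form a basis of the space of states.

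**(IV)** Let $U$ be real, let $|\kappa_\uparrow|=|\kappa_\downarrow|=1$, and assume (9). Then every regular solution is invariant under $k\to\bar k$, $\lambda\to\bar\lambda$, and the vectors $\Psi(t)$ are mutually orthogonal. If $M'$ is the number of conjugate pairs of non-real momenta, then

$$\|\Psi(t)\|^2=(-1)^{M'}\langle t|t\rangle>0. \tag{10}$$

For $\kappa_\uparrow=\kappa_\downarrow=1$, equations (8) and (10) are the conjecture of [9]. The additional factor $N!$ in that paper comes from summing over all orderings of the electrons.

## 3 The fundamental composition rules

For a pair of rapidities we define

$$f(z,z')=\frac1{z-z'},\qquad f(z,\lambda)=e(\lambda-s(z)),\qquad f(\lambda,z)=1,\qquad f(\lambda,\lambda')=\frac{\lambda-\lambda'-2iu}{\lambda-\lambda'}.$$

When $f$, or a function of one rapidity, has a set as an argument, we mean the product over its elements. Within a regular set, $f$ is finite and non-zero. We normalize the wave functions so that they are symmetric in each kind of rapidity:

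$$B(\mathbf x|t)=\frac{\psi(\mathbf x|t)}{\prod_{i<j}(z_i-z_j)},\qquad C(\mathbf x|t)=\frac{\prod_{j,l}e(\lambda_l-s_j)}{\prod_{i<j}(z_j-z_i)}\,\psi(\mathbf x|t^\vee). \tag{11}$$

Cut a configuration into an initial part $\mathbf x_1$ and the remainder $\mathbf x_2$. Group the permutations in (4) according to the set $I$ of rapidities they assign to $\mathbf x_1$. Using $e(-x)=1/e(x)$ for the second identity, we find

$$B(\mathbf x|t)=\sum_{t=I\sqcup J}f(I,J)B(\mathbf x_1|I)B(\mathbf x_2|J),\qquad C(\mathbf x|t)=\sum_{t=I\sqcup J}f(J,I)C(\mathbf x_1|I)C(\mathbf x_2|J). \tag{12}$$

A factor is zero if the numbers of rapidities do not match the configuration.

Given a function $r$ of one rapidity, we set

$$a_j(t)=r(t_j)\prod_{k\ne j}\frac{f(t_k,t_j)}{f(t_j,t_k)},\qquad\text{so that}\qquad \prod_{j\in J}a_j=r(J)\frac{f(I,J)}{f(J,I)}. \tag{13}$$

Equations (5) take the form (1) for the *physical* choice

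$$r(z)=(-1)^{N-1}z^L/\kappa_\uparrow,\qquad r(\lambda)=\kappa_\uparrow/\kappa_\downarrow. \tag{14}$$

By (12) and (13), they ensure that moving the first electron from $x_1$ to $x_1+L$, and listing it last, multiplies $\psi$ by $(-1)^{N-1}\kappa_{\sigma_1}$. This is the twisted boundary condition.

We now turn (12) into an algebra. A *kernel* $X(t'|t)$ is a family of meromorphic functions, one for each $(N,M)$, of two regular sets with $N$ charge and $M$ spin rapidities each. We require symmetry in each of the four groups of variables. The only singularities allowed are simple poles where a rapidity of $t$ equals a rapidity of the same kind in $t'$. The product of kernels is

$$(X*Y)(t'|t)=\sum f(I,J)\,f(J',I')\,X(I'|I)\,Y(J'|J). \tag{15}$$

The sum runs over $t=I\sqcup J$ and $t'=I'\sqcup J'$, where $I$ and $I'$ contain equally many rapidities of each kind.

This product is associative. Its unit equals $1$ on the empty sets and $0$ otherwise. A kernel with $X(\emptyset|\emptyset)=1$ has an inverse, found recursively in the number of rapidities.

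For an interval $\Lambda$ put $S_\Lambda(t'|t)=\sum_{\mathbf x\subset\Lambda}C(\mathbf x|t')B(\mathbf x|t)$. If $\Lambda_1$ lies immediately to the left of $\Lambda_2$, equation (12) gives

$$S_{\Lambda_1\cup\Lambda_2}=S_{\Lambda_1}*S_{\Lambda_2}.$$

For a rapidity $\xi$ of either kind, define the residue

$$(\partial_\xi X)(t'|t)=\lim_{\zeta\to\xi}(\zeta-\xi)\,X(t'\cup\xi\,|\,t\cup\zeta).$$

We also need three operations which preserve the product:

$$\mathsf R_\xi X=f(t,\xi)f(\xi,t')X,\qquad \mathsf L_\xi X=f(\xi,t)f(t',\xi)X,\qquad \mathsf D_rX=\frac{r(t)}{r(t')}X .$$

A term of (15) is singular at $\zeta=\xi$ only if both variables belong to the same factor. Hence

$$\partial_\xi(X*Y)=\partial_\xi X*\mathsf L_\xi Y+\mathsf R_\xi X*\partial_\xi Y,\qquad \partial_\xi\mathsf D_r=\mathsf D_r\partial_\xi. \tag{16}$$

Two kernels play a basic role. The first is the half-line sum $Y=S_{[1,\infty)}$, continued analytically from the region $\max|z_i|<\min|z'_j|$. In appendix A we prove that it is indeed a kernel and that

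$$\partial_\lambda Y=0,\qquad \partial_zY=-z\,\mathsf R_zY*\omega_z. \tag{17}$$

Here $\omega_z$ equals $1$ on the empty sets. On a single spin rapidity it is

$$\omega_z(\lambda'|\lambda)=\frac{4u^2}{(\lambda-s(z)+iu)(\lambda'-s(z)+iu)},$$

and it is zero otherwise.

The second is Izergin's determinant [16]. It vanishes on sets that contain a charge rapidity. On the other sets, with $c=2iu$, it is

$$K(\lambda'|\lambda)=\frac{\prod_{l,m}(\lambda_l-\lambda'_m-c)}{\prod_{l<m}(\lambda_l-\lambda_m)(\lambda'_m-\lambda'_l)}\det\Big[\frac{c}{(\lambda_l-\lambda'_m)(\lambda_l-\lambda'_m-c)}\Big]. \tag{18}$$

Appendix B shows that

$$\partial_\lambda K=2iu\,\mathsf R_\lambda K,\qquad \omega_z*\mathsf L_zK=\mathsf R_zK. \tag{19}$$

The second identity in (19) absorbs the factor $\omega_z$ in (17). Put $Z=Y*K$, $\rho(z)=-z$ and $\rho(\lambda)=2iu$. Equations (16), (17) and (19) then give, for both kinds of rapidity,

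$$\partial_\xi Z=\rho(\xi)\,\mathsf R_\xi Z,\qquad \partial_\xi Z^{-1}=-\rho(\xi)\,\mathsf L_\xi Z^{-1}. \tag{20}$$

The second relation follows from the first by applying (16) to $Z*Z^{-1}=1$.

For any holomorphic non-vanishing $r$, possibly defined only on a union of small discs, we define

$$S_r=Z*\mathsf D_rZ^{-1}. \tag{21}$$

By (16) and (20), the two contributions to $\partial_\xi S_r$ cancel. Thus *$S_r$ is holomorphic for every $r$*.

For the choice (14), constant factors drop out of $\mathsf D_r$, so $\mathsf D_r$ translates a chain by $L$ sites and leaves $K$ fixed. Since $Y=S_{[1,L]}*\mathsf D_rY$, we obtain

$$S_{[1,L]}=Y*\mathsf D_rY^{-1}=S_r .$$

The scalar product of the Hubbard chain is therefore one member of the family (21).

## 4 The scalar products and the norm formula

### 4.1 The scalar product of two solutions

Let $r$ be arbitrary, and let $t'$ and $t^0$ be regular solutions of (1), with $a_j$ given by (13). We shall show that

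$$S_r(t'|t^0)=\delta_{t',t^0}\,\nu(t^0)\det G,\qquad G_{jk}=\frac{\partial a_j}{\partial t_k}(t^0), \tag{22}$$

where $\delta_{t',t^0}$ refers to equality of sets and

$$\nu(t)=\prod_j\big(-\rho(t_j)\big)\prod_{j\ne k}f(t_j,t_k)\ne0 .$$

Keep $t'$ fixed and let $t$ vary near $t^0$. Insert (13) into (21) and use the Bethe equations for $t'$. This gives

$$S_r(t'|t)=\sum_JF_J\prod_{j\in J}a_j(t),\qquad F_J=\sum_{J'}f(J,I)f(I',J')\,Z^{-1}(J'|J)\,Z(I'|I). \tag{23}$$

The functions $F_J$ do not depend on $r$. Writing $a_j=1+(a_j-1)$, we have

$$S_r(t'|t)=\sum_A\Phi_A\prod_{j\in A}(a_j-1),\qquad \Phi_A=\sum_{J\supset A}F_J . \tag{24}$$

Notice that $\Phi_\emptyset=(Z^{-1}*Z)(t'|t)$, which is zero unless the sets are empty.

Let $\mathcal C$ be the set of indices $j$ for which $t^0_j$ also occurs in $t'$, and put $\epsilon_j=t_j-t^0_j$. Near $t^0$, each $F_J\prod_{j\in\mathcal C}\epsilon_j$ is holomorphic. For $j\in A\cap\mathcal C$, the pole of $\Phi_A$ at $\epsilon_j=0$ comes only from the factor $Z^{-1}$. By (20),

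$$\operatorname*{res}_{\epsilon_j=0}\Phi_A(t'|t)=-\rho(t^0_j)\,f(t^0_j,\hat t\,)\,f(\hat t',t^0_j)\,\Phi_{A\setminus j}(\hat t'|\hat t\,), \tag{25}$$

where a hat denotes removal of that rapidity.

Consider the iterated residue of $\Phi_A$ in all the variables $\epsilon_j$ with $j\in A$. It is zero if $A\not\subset\mathcal C$, because one of the poles is then absent. If $A\subset\mathcal C$, equation (25) reduces it to a multiple of $\Phi_\emptyset$ in the remaining variables. It is therefore zero unless $A=\mathcal C=\{1,\dots,n\}$, in which case it equals $\nu(t^0)$.

We now use the freedom in $r$. In a small disc around each $t^0_j$, replace $r(\xi)$ by $r(\xi)e^{X(\xi-t^0_j)}$. Both $t'$ and $t^0$ remain solutions, and $G$ becomes $G+X$. For large $X$ this matrix is strictly diagonally dominant. Hence, for all small $\delta$,

$$a_j-1\ne0\quad\text{whenever } |\epsilon_j|=\delta \text{ and } |\epsilon_k|\le\delta \text{ for all } k. \tag{26}$$

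We evaluate in two ways the integral

$$\mathcal I=\oint_{|\epsilon_1|=\dots=|\epsilon_n|=\delta}\frac{S_r(t'|t)}{\prod_j(a_j-1)}\,\frac{d^n\epsilon}{(2\pi i)^n}.$$

First, $\mathcal I$ does not depend on $\delta$ and its numerator is holomorphic. Letting $\delta\to0$ replaces the numerator by $S_r(t'|t^0)$ and the denominators by their linear parts. The remaining integral is $1/\det(G+X)$. Indeed, integrating over one variable produces the inverse of a diagonal entry and leaves the Schur complement, which is again strictly diagonally dominant.

Second, we insert (24). The term $A$ has the denominator $\prod_{j\notin A}(a_j-1)$. By (26), this has no zeros when the variables with $j\in A$ move inside their circles. We integrate over these variables first and obtain the iterated residue computed above. Thus $\mathcal I=\delta_{t',t^0}\,\nu(t^0)$.

Comparing the two results, we have for large $X$

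$$S_r(t'|t^0)=\delta_{t',t^0}\,\nu(t^0)\det(G+X).$$

The left side is the coefficient of $\prod_{j\in\mathcal C}\epsilon_j$ in the Taylor series of (23) multiplied by $\prod_{j\in\mathcal C}\epsilon_j$. The parameter $X$ enters that expression only through the factors $e^{X\epsilon_j}$, so the left side is a polynomial in $X$. The identity therefore holds at $X=0$, which proves (22).

We now specialize to (14). Each $a_j$ is a constant multiple of $e^{i\chi_j}$, so $\det G=i^M\det\mathcal G/\prod_jz_j$. Moreover,

$$\nu(t)=(-2iu)^M\prod_jz_j\;\frac{\prod_{j,l}e(\lambda_l-s_j)}{\prod_{i\ne j}(z_i-z_j)}\;\prod_{l<m}\Big(1+\frac{4u^2}{(\lambda_l-\lambda_m)^2}\Big).$$

The middle fraction is exactly the normalization introduced in (11). Removing it gives (8), and statement (I) is proved.

### 4.2 The linear independence

Formula (8) does not decide whether a vector is non-zero when $\det\mathcal G=0$. For this we need a version of (22) that remains informative at multiple solutions.

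Let $t'$ and $t^0$ be *isolated* regular solutions of (5). We claim that

$$\oint_\Gamma\frac{S_{[1,L]}(t'|t)}{\prod_j(a_j(t)-1)}\,\frac{d^nt}{(2\pi i)^n}=\delta_{t',t^0}\,\nu(t^0), \tag{27}$$

where $\Gamma$ is the cycle $|a_j-1|=\delta$, $j=1,\dots,n$, near $t^0$.

We use the standard properties of an isolated zero [21, chapter 5]. Near such a point the map $(a_1,\dots,a_n)$ is finite and open. For generic $\gamma$ close to $(1,\dots,1)$, the nearby solutions $t^1,\dots,t^\mu$ of $a_j=\gamma_j$ are simple. The integral over $\Gamma$ with the deformed denominators is the sum of the local residues at these points.

Take disjoint discs around the distinct rapidities occurring in $t'\cup t^0$. On each disc divide $r$ by a generic constant close to $1$, and call the resulting function $\tilde r$. Its Bethe equations near $t^0$ have the form $a_j=\gamma_j$. By openness they also have a solution $\tilde t'$ near $t'$. This solution is one of the $t^\beta$ if $t'=t^0$, and is none of them otherwise. Applying (22) to $\tilde r$, we get

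$$\oint_\Gamma\frac{S_{\tilde r}(\tilde t'|t)}{\prod_j(a_j/\gamma_j-1)}\,\frac{d^nt}{(2\pi i)^n}=\sum_{\beta=1}^\mu\frac{S_{\tilde r}(\tilde t'|t^\beta)}{\det G(t^\beta)}=\delta_{t',t^0}\,\nu(\tilde t').$$

The function $S_{\tilde r}$ is a Laurent polynomial in the constants, with holomorphic coefficients. We may therefore let the constants tend to $1$, and (27) follows.

The left side of (27) is the pairing of $C(\cdot|t')$ with a vector that depends only on $t^0$. Hence the vectors $C(\cdot|t')$ belonging to isolated regular solutions are linearly independent. Applying this to the inverse twists gives the same conclusion for the vectors $\Psi(t)$.

## 5 The solutions of the nested Bethe Ansatz equations

### 5.1 The number of solutions is finite

To complete the proof of (II) we must exclude continuous families of regular solutions. Define

$$Q(s)=\prod_l(s-\lambda_l),\qquad P_1(s)=\prod_j(s-s_j),\qquad \tau_1=\frac{\kappa_\downarrow}{\kappa_\uparrow},\qquad \tau_2=\frac{(-1)^L}{\kappa_\uparrow\kappa_\downarrow}.$$

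For a polynomial $Q$ we write $Q^\pm(s)=Q(s\pm iu)$.

The first equation in (5) says that the distinct numbers $z_j$ are zeros of $F(z)=z^LQ^--\kappa_\uparrow Q^+$, where $s=s(z)$. The involution $z\to-1/z$ fixes $s$, and $(z-z_j)(-1/z-z_j)=-2iz_j(s-s_j)$. Therefore $P_1$ divides $F(z)F(-1/z)$, regarded as a polynomial in $s$. This defines a polynomial $P_2$ of degree $L+2M-N$ by

$$P_1P_2=T\,Q^+Q^--\kappa_\uparrow(Q^+)^2-(-1)^L\kappa_\uparrow^{-1}(Q^-)^2, \tag{28}$$

where $T(s)=z^L+(-1/z)^L=(2is)^L+\dots$.

The second equation in (5) is the case $\alpha=1$ of

$$\frac{P_\alpha(\lambda_l-iu)}{Q(\lambda_l-2iu)}=-\tau_\alpha\frac{P_\alpha(\lambda_l+iu)}{Q(\lambda_l+2iu)}. \tag{29}$$

Evaluating (28) at $s=\lambda_l\pm iu$ shows that (29) also holds for $\alpha=2$.

By regularity, the poles $\lambda_l\mp iu$ of $P_\alpha/(Q^+Q^-)$ are simple. By (29), their residues are in the ratio $-\tau_\alpha$. Partial fractions then give

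$$\frac{P_\alpha}{Q^+Q^-}=\tau_\alpha\, g(s+iu)-g(s-iu),$$

where $g$ is a polynomial plus simple poles at the $\lambda_l$. In other words, there are polynomials $Q_\alpha$ of bounded degree such that

$$P_\alpha=\tau_\alpha Q_\alpha^+Q^--Q_\alpha^-Q^+ . \tag{30}$$

If $\tau_\alpha=1$, we subtract a multiple of $Q$ so that $Q_\alpha$ has no $s^M$ term. Combining (30) at $s=s_j$ with $F(z_j)=0$, we also obtain

$$z_j^L\,Q_1^-(s_j)=\kappa_\downarrow\,Q_1^+(s_j). \tag{31}$$

Suppose that there are infinitely many regular solutions. Their image in the variables $(s_j,\lambda_l)$ is an infinite constructible set, and so it is unbounded. Choose a sequence of solutions with $R=\max(|s_j|,|\lambda_l|)\to\infty$, and put $s=Rx$.

Along a subsequence, the monic multiples of $Q,P_1,P_2$ converge to monic polynomials $q,p_1,p_2$ in $x$. For $P_2$ this follows from (28), which becomes

$$p_1p_2=x^Lq^2. \tag{32}$$

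The polynomial $qp_1$ has a root of modulus one. By (32), $q$ must then have a root $x_0\ne0$, say of multiplicity $m\geq1$.

Divide each $Q_\alpha(Rx)$ by its largest coefficient and pass to a further subsequence, with limits $q_\alpha\neq0$. We estimate the order of $p_\alpha$ at $x_0$ in two cases.

*The case $\tau_\alpha\ne1$.* Equation (30) gives $p_\alpha\propto qq_\alpha$, so the order is at least $m$. For $\alpha=1$ it is strictly larger. Indeed, $p_1(x_0)=0$ means that some $s_j/R$ tends to $x_0$, so $|z_j|+1/|z_j|\to\infty$. If $q_1(x_0)$ were non-zero, equation (31) would instead give $z_j^L\to\kappa_\downarrow$.

*The case $\tau_\alpha=1$.* Now $q_\alpha$ is not a multiple of $q$, and (30) gives $p_\alpha\propto q_\alpha'q-q_\alpha q'$. The rational function $g=q_\alpha/q$ therefore satisfies $g'\propto p_\alpha/q^2$. By (32), $g'$ has no finite zeros except possibly $x=0$. Condition (9) gives $\deg p_\alpha\ge2M$, so $g$ has a pole at infinity.

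Let $g$ have degree $D$ and $k$ distinct poles. The poles contribute $D-k$ to the ramification, and the only other possible contribution is at most $D-1$, from $x=0$. The Riemann–Hurwitz formula gives $2D-2\le2D-k-1$, so $k=1$. Thus $g$ is a polynomial, and the order of $p_\alpha$ at $x_0$ is $2m$.

In all cases the order of $p_1$ exceeds $m$ and that of $p_2$ is at least $m$. This contradicts (32). Hence the regular solutions are finite in number, and section 4.2 applies to all of them. This proves (II).

### 5.2 The completeness

By (II), a sector has at most $d$ regular solutions when $\tau_1,\tau_2\neq1$. We now construct $d$ solutions at large twists. Fix non-zero numbers $\alpha\ne\beta$ and put

$$\kappa_\uparrow=\alpha\eta^{-L},\qquad \kappa_\downarrow=\beta\eta^{-L},\qquad z_j=w_j/\eta,\qquad \lambda_l=s_l+v_l .$$

For distinct non-zero $w_j$, the differences $\lambda_l-s_j$ with $j\neq l$ and $\lambda_l-\lambda_m$ are of order $1/\eta$. Equations (5) are then holomorphic at $\eta=0$, where they reduce to

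$$w_j^L=\alpha\quad(j>M),\qquad w_l^L=\alpha\,e(v_l),\qquad e(v_l)=\beta/\alpha\quad(l\le M).$$

We obtain a solution by choosing $N-M$ distinct $L$-th roots of $\alpha$ and $M$ distinct $L$-th roots of $\beta$. Each $v_l$ is finite and differs from $\pm iu$. The Jacobian is triangular and non-zero. The implicit function theorem therefore gives $d$ distinct regular solutions for an open set of twists, whatever the value of $U\neq0$.

The set of twists with at least $d$ regular solutions is constructible, by Chevalley's theorem. Since it contains an open set, it contains the complement of an algebraic curve. Let $\mathcal D$ be a polynomial that vanishes on these curves for all sectors, and also on $\tau_1=1$ and $\tau_2=1$.

For $\mathcal D\ne0$ each sector has exactly $d$ solutions, and by (II) their vectors form a basis. The non-zero covector $\psi(\cdot|t^\vee)$ annihilates every basis vector other than $\Psi(t)$. It cannot annihilate $\Psi(t)$ as well, so $\det\mathcal G\neq0$. This proves (III), and gives the resolution of the identity

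$$\sum_t\frac{\psi(\mathbf x|t)\,\psi(\mathbf x'|t^\vee)}{\langle t|t\rangle}=\delta_{\mathbf x,\mathbf x'},$$

with denominators given by (8).

## 6 Complementary results

### 6.1 The Hermitian model

Let $U$ be real and $|\kappa_\uparrow|=|\kappa_\downarrow|=1$. If $t$ is a regular solution, then so is $\bar t=\{1/\bar z_j;\bar\lambda_l\}$. Conjugating (4) gives $\overline{\psi(\mathbf x|t)}=\psi(\mathbf x|\bar t^{\,\vee})$. The Hermitian product of $\Psi(t')$ and $\Psi(t)$ is therefore $\langle\bar t'|t\rangle$.

Under (9) we have $\langle\bar t|t\rangle>0$ by (II). Statement (I) then forces $\bar t=t$ as a set, a property known for the Heisenberg chain from Vladimirov's work [22]. Conjugation permutes the charge rapidities by $M'$ transpositions, and $\psi$ is antisymmetric in them. This gives (10), and orthogonality follows from (I). Statement (IV) is proved. In particular, every regular solution is non-degenerate.

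A non-zero polynomial vanishes only on a subset of measure zero of the torus $|\kappa_\uparrow|=|\kappa_\downarrow|=1$. The Bethe vectors are thus an orthogonal basis for almost all twist angles. At the remaining angles, compactness of the unitary group shows that an orthonormal eigenbasis is obtained as a limit of normalized Bethe vectors.

### 6.2 The real solutions

We now take $U>0$, periodic boundary conditions and $2M\le N\le L$. With real branches in (7), the Lieb–Wu equations are

$$\chi_j=2\pi I_j,\qquad \chi_{N+l}=2\pi J_l, \tag{33}$$

where $I_j\in\mathbb Z+M/2$ and $J_l\in\mathbb Z+(N-M+1)/2$.

**(V)** Suppose that the $I_j$ are distinct modulo $L$, that the $J_l$ are distinct, and that $|J_l|\le(N-M-1)/2$. Then (33) has exactly one real solution. It is analytic in $U>0$, and its Bethe vector is non-zero.

To prove this, note first that any real solution is regular. Equal $z_j$ would give equal $I_j$ modulo $L$, and equal $\lambda_l$ would give equal $J_l$. By (8) and (10), every real solution therefore has $\det\mathcal G>0$. It remains to show that the Brouwer degree of (33) is one.

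For $0\le h\le1$ consider the system

$$Lk_j-h\sum_l\theta_1(\lambda_l-s_j)=2\pi I_j,\qquad \sum_j\theta_1(\lambda_l-hs_j)-h\sum_m\theta_2(\lambda_l-\lambda_m)=2\pi J_l .$$

The $k_j$ are bounded uniformly in $h$. Suppose that, along a sequence of solutions, $p\ge1$ of the $\lambda_l$ tend to $+\infty$ while the others stay bounded above. Add the corresponding $p$ equations. The terms $\theta_2$ within this group cancel, so the lower limit of the left side is at least $\pi p(N-M+p)$. The right side is at most $\pi p(N-M-p)$, which is a contradiction. Escape to $-\infty$ is excluded in the same way.

The degree is thus independent of $h$. At $h=0$ the equations decouple and have one solution, with positive Jacobian. The degree is one, and (33) has exactly one real solution. Analyticity follows from the implicit function theorem.

For $N$ even and $M$ odd, statement (V) covers the quantum numbers $I_j=j-(N+1)/2$ and $J_l=l-(M+1)/2$. The branch with these numbers that continues to $U=\infty$ gives the ground state wherever its vector is non-zero [5,14]. Goldbaum proved non-vanishing for $N+M\le L$, and otherwise outside a possible finite set of couplings [14]. We conclude that there are no exceptional couplings at any filling $N\le L$, including half filling, and that no other real solution has these quantum numbers.

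## 7 Conclusions

We have proved the Göhmann–Korepin norm formula and extended it to twisted boundary conditions and complex coupling. Under condition (9), every regular solution of the nested equations gives a non-zero state. For every $U\ne0$ and generic twists these states form a basis, so the Bethe energies give the whole spectrum with the correct multiplicities.

Two questions remain open. First, we have not determined the exceptional curve $\mathcal D=0$. It contains the periodic point, where descendant states are needed. There we have proved non-vanishing, orthogonality and the norm formula, but completeness only in the limiting sense of section 6.1. Second, our proofs concern the wave functions (4) as eigenvectors of the Hamiltonian. At a simple energy level these are proportional to the algebraic vectors of [8] whenever the latter are non-zero, but we have not proved the identification in general.

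The argument of section 4 uses only the residue relations (20). It may therefore apply to other models with a non-additive $R$-matrix, such as the Bariev chain treated in [8].

## Appendix A: The half-line kernel

Let $W=S_{\{1\}}$. Let $\mathsf D$ denote translation by one site, which is multiplication by $q=\prod z_j/\prod z_j'$. For $\max|z_i|<\min|z'_j|$ the sum defining $Y$ converges absolutely. Separating the first site gives $Y=W*\mathsf DY$, that is,

$$(1-q)\,Y=(W-1)*\mathsf DY. \tag{A.1}$$

On sets without charge rapidities, both $W$ and $Y$ coincide with the unit. The right side of (A.1) therefore involves $Y$ only with fewer charge rapidities, and $Y$ is rational. For $N=1$ we have $Y=W/(1-z/z')$. For $N\ge2$ we must show that the apparent pole at $q=1$ is absent.

Let $H_\infty$ be the Hamiltonian on the infinite lattice, which is a symmetric matrix in the configuration basis. Let $\Pi$ project onto configurations in $[1,\infty)$. Since $B$ and $C$ solve the Schrödinger equation,

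$$\big(E(t')-E(t)\big)\,Y(t'|t)=C(t')^{T}\,[H_\infty,\Pi]\,B(t).$$

Only the hopping between sites $0$ and $1$ contributes to the commutator. The commutator requires all negative sites to be empty, conserves both particle numbers on $\{0,1\}$, and acts as the identity on $[2,\infty)$. Applying (12) between sites $1$ and $2$, we find

$$\big(E(t')-E(t)\big)\,Y=V*\mathsf DY. \tag{A.2}$$

Here $V$ is a finite sum over configurations on two sites. It is holomorphic, and it vanishes on sets without charge rapidities, including the empty set.

We show by induction on $N$ that $\tilde Y=Y\prod_{i,j}(z_i-z'_j)$ is holomorphic. This is clear for $N\le1$. For $N\ge2$, equations (A.1) and (A.2) and the induction hypothesis show that both $(1-q)\tilde Y$ and $(E(t')-E(t))\tilde Y$ are holomorphic.

The hypersurface $q=1$ is irreducible. The energy difference does not vanish identically on it, as one sees by replacing $(z_1,z_2)$ with $(bz_1,z_2/b)$. The singular set of $\tilde Y$ therefore has codimension at least two, and it is removable. Thus $Y$ is a kernel and $\partial_\lambda Y=0$.

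Finally, apply (16) to $Y=W*\mathsf DY$. Since $W$ has no poles, $X=\partial_zY$ satisfies

$$X=\mathsf R_zW*\mathsf DX. \tag{A.3}$$

As with (A.1), a solution of (A.3) is determined by its values on sets without charge rapidities. The $N=1$ formula for $Y$, together with (4) and (11), shows that these values are $-z\,\omega_z$. The expression $-z\,\mathsf R_zY*\omega_z$ has the same values there. It also solves (A.3), because $\mathsf D\omega_z=\omega_z$. This proves (17).

## Appendix B: The spin kernel

The function (18) is symmetric, has poles only at $\lambda_l=\lambda'_m$, and vanishes as any $\lambda_l\to\infty$. The residue of its determinant at $\lambda_M=\lambda'_M$ comes from one corner entry. Multiplying by the prefactor gives the first identity in (19).

The second identity is the one-site case of Korepin's sum formula [1]. We include a proof in our conventions. Put $p=s(z)-iu$, so that

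$$f(z,\lambda)=\frac{\lambda-p-c}{\lambda-p},\qquad \omega_z(\lambda'|\lambda)=\frac{-c^2}{(\lambda-p)(\lambda'-p)}.$$

We show by induction on $M$ that $\mathcal E=\omega_z*\mathsf L_zK-\mathsf R_zK$ vanishes. The case $M=0$ is trivial. For $M=1$ the statement is

$$\frac{-c^2}{(\lambda-p)(\lambda'-p)}=\frac{c}{\lambda-\lambda'}\big[f(z,\lambda')-f(z,\lambda)\big],$$

which is immediate.

Let $M\ge2$. Equation (16) gives $\partial_\mu\mathcal E=c\,f(z,\mu)\,\mathsf R_\mu\mathcal E$. By the induction hypothesis, $\mathcal E$ therefore has no poles at $\lambda_l=\lambda'_m$. The simple poles at $\lambda_l=\lambda_m$ cancel by symmetry. Only simple poles at $\lambda_l=p$ remain, and $\mathcal E$ vanishes as $\lambda_l\to\infty$. Hence

$$\mathcal E=\frac{\gamma}{\prod_l(\lambda_l-p)},$$

with $\gamma$ independent of the $\lambda_l$.

Now set $\lambda_1=p+c$. All terms in which $\lambda_1$ is an argument of $\mathsf L_zK$ vanish. In the other terms of $\omega_z*\mathsf L_zK$ we have $f(\lambda_1,\lambda_l)f(z,\lambda_l)=1$ for $l\ge2$. Thus $\mathcal E$ has no pole at $\lambda_2=p$, and so $\gamma=0$.

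## Appendix C: The two-particle state

As a check of the signs in (8), take $L=1$, $N=2$, $M=1$, where the only configuration is a doubly occupied site. Put $\Delta_j=(\lambda-s_j)^2+u^2$. Directly from (4),

$$\langle t|t\rangle=\frac{4u^2(s_1-s_2)^2}{\Delta_1\Delta_2}.$$

The right side of (8) is

$$\frac{4u^2\,[\Delta_1+\Delta_2+2u(\cos k_1+\cos k_2)]}{\Delta_1\Delta_2}.$$

Eliminating $\kappa_\uparrow$ from the two charge equations and dividing by $z_1-z_2$ gives

$$(\lambda-s_1)(\lambda-s_2)+u^2=-u(\cos k_1+\cos k_2).$$

The square bracket then equals $(s_1-s_2)^2$, and the two expressions agree.
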